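\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb}
\newcommand{\mcl}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\cc}{\mathbf c}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\acr}{\text{across }}
\newcommand{\aro}{\text{around }}

\title{The dimension of Liouville quantum gravity\\ with central charge $\cc$ is $4+\cc/3+o(\cc)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The distance exponent $Q(\xi)$ of Liouville first passage percolation determines the Hausdorff dimension of Liouville quantum gravity (LQG). Its value is known only at $\xi=1/\sqrt6$, which corresponds to the Brownian sphere. We prove that $Q'(1/\sqrt6)=-6$. Equivalently, LQG with matter central charge $\cc$ has dimension $4+\cc/3+o(\cc)$ as $\cc\to0$. Thus the formula proposed by Ding and Gwynne is correct to first order at pure gravity, and Watabiki's formula is not. The main step is an analog of Makarov's theorem: in the conformal embedding of the Brownian sphere, the length measure of a geodesic has Euclidean dimension exactly one. We prove this by sliding the two sides of the geodesic against each other and continuing the amount of sliding to complex values.
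\end{abstract}

\section{Introduction}

\subsection{Main results}

Let $h$ be the whole-plane Gaussian free field (GFF). Write $h_r(z)$ for its average over the circle $\bdy B_r(z)$, and normalize $h$ so that $h_1(0)=0$. Let $h_\ep^*$ be the convolution of $h$ with the heat kernel at time $\ep^2/2$. \emph{Liouville first passage percolation} (LFPP) with parameter $\xi>0$ is the metric
\begin{equation}\label{eqn-lfpp}
D^{\xi,\ep}(z,w)=\inf_{P:z\to w}\int_0^1e^{\xi h_\ep^*(P(t))}|P'(t)|\,dt ,
\end{equation}
where $P$ ranges over piecewise smooth paths. The \emph{distance exponent} $Q=Q(\xi)$ is defined by
\begin{equation}\label{eqn-Q}
\frac{\log D^{\xi,\ep}(\bdy B_1(0),\bdy B_2(0))}{\log\ep^{-1}}\longrightarrow\xi Q-1\quad\text{in probability as }\ep\to0 .
\end{equation}
It exists, is continuous, and is strictly decreasing on $(0,0.7)$~\cite[Proposition 1.1]{dg-tight}. The same exponent governs LFPP for the discrete GFF~\cite{ang,dgs}.

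When $Q(\xi)>2$, a deterministic multiple of $D^{\xi,\ep}$ converges as $\ep\to0$ to the \emph{Liouville quantum gravity} (LQG) metric $D^\xi$~\cite{dddf,gm}. Its coupling constant $\gamma\in(0,2)$, matter central charge $\cc$ and Hausdorff dimension $d_\gamma$ satisfy~\cite{dg-dim,gp-kpz}
\begin{equation}\label{eqn-params}
Q=\frac2\gamma+\frac\gamma2,\qquad \cc=25-6Q^2,\qquad d_\gamma=\frac\gamma\xi .
\end{equation}
\emph{Pure gravity} is the case $\cc=0$, $\gamma=\sqrt{8/3}$. There $d_\gamma=4$, so $\xi$ and $Q$ take the values
\[
\xi_0:=1/\sqrt6,\qquad Q_0:=5/\sqrt6 .
\]

\begin{thm}\label{thm-main}
The function $Q$ is differentiable at $\xi_0$, and $Q'(\xi_0)=-6$. Equivalently, $\gamma\mapsto d_\gamma$ has derivative $5/\sqrt6$ at $\gamma=\sqrt{8/3}$, that is,
\[
d_\gamma=4+\frac{\cc}{3}+o(\cc)\qquad\text{as }\cc\to0 .
\]
\end{thm}

The constant comes from the following result on the pure gravity metric $D:=D^{\xi_0}$. Geodesics are parametrized by length. The \emph{length measure} $\ell_P$ of a geodesic $P$ is the pushforward of Lebesgue measure under $P$.

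\begin{thm}\label{thm-dim}
Almost surely, for every $D$-geodesic $P:[0,T]\to\BB C$ and Lebesgue-a.e.\ $t\in[0,T]$,
\[
\lim_{r\to0}\frac{\log\ell_P(B_r(P(t)))}{\log r}=1
\qquad\text{and}\qquad
\lim_{r\to0}\frac{h_r(P(t))}{\log r^{-1}}=-\frac1{\sqrt6}.
\]
In particular, $\ell_P$ has Euclidean Hausdorff dimension one.
\end{thm}

\subsection{Background and significance}

Finding $Q(\xi)$, or equivalently $d_\gamma$, is a central open problem about the LQG metric. The one known value, $d_{\sqrt{8/3}}=4$, comes from the identification of pure gravity with the Brownian sphere~\cite{ms,gm}. For other parameters there are inequalities. Ding, Gwynne and Sep\'ulveda~\cite{dgs} proved that $Q(\xi)>0$ for all $\xi$, and further bounds appear in~\cite{ding-goswami,dg-dim,gp-bounds,ang,improved}. To our knowledge, Theorem~\ref{thm-main} is the first exact computation of how the dimension changes when matter is coupled to gravity.

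Two formulas have received the most attention. In terms of $\xi$, the prediction of Watabiki~\cite{watabiki} and the proposal of Ding and Gwynne~\cite{dg-dim} read
\[
\xi Q=1-\xi^2\qquad\text{and}\qquad\xi Q=1-\xi/\sqrt6 ,
\]
respectively. Both are correct at $\xi_0$, and neither holds for all $\xi$: the first fails for small $\xi$~\cite{ding-goswami} and the second for large $\xi$~\cite{dgs}. The first gives $Q'(\xi_0)=-7$, that is, $d_\gamma=4+12\cc/35+o(\cc)$. By Theorem~\ref{thm-main}, it is false for every small $\cc\neq0$. The second gives $Q'(\xi_0)=-6$, so it is tangent to the true exponent. This helps to explain why it fits the simulations of random planar maps by Barkley and Budd~\cite{bb} so closely. We do not obtain the value of $Q$ at any other point.

Fan and Goswami~\cite{fg} showed that LQG geodesics have Euclidean dimension greater than one. By Theorem~\ref{thm-dim}, the length of a pure gravity geodesic is nevertheless carried by a set of dimension one. This is the behavior that Makarov~\cite{makarov} found for harmonic measure, and his variance estimate enters our proof. Other aspects of the field along a geodesic are studied in~\cite{bbg}.

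\subsection{Outline of the proof}

Near a typical point of a geodesic, the Brownian sphere looks like the \emph{bigeodesic Brownian plane} of Mourichoux~\cite{mou}. This space consists of two half-planes glued along a geodesic line. He showed that its law does not change if one half is shifted along the line by a distance $\theta\in\BB R$.

We let $\theta$ be complex. A positive imaginary part corresponds to inserting a flat strip between the two halves, as in the complex earthquakes of Teichm\"uller theory~\cite{mcmullen}. The conformal embedding is holomorphic in $\theta$, so the logarithm of the Euclidean size of a geodesic segment is harmonic in $\theta$. When the strip is present, the length measure is comparable to harmonic measure seen from inside the strip, which has dimension one. Poisson's formula transfers this conclusion to real $\theta$, on average. Section~\ref{sec-twist} makes this precise as a deterministic theorem on conformal welding.

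In Section~\ref{sec-dim} we show that geodesics are regular enough for that theorem to apply, and deduce Theorem~\ref{thm-dim}. In Section~\ref{sec-main} we prove Theorem~\ref{thm-main}. The $\xi$-derivative of the logarithm of an LFPP distance is the average of the field along the geodesic. We show that Theorem~\ref{thm-dim} determines this average, up to a small error, for all $\xi$ near $\xi_0$.

\subsection{Notational conventions}

Balls $B_r(z)$, annuli $\BB A_{r,R}(z)=B_R(z)\setminus\ol{B_r(z)}$ and diameters are Euclidean unless we say otherwise, and $\BB D=B_1(0)$. For a length metric $d$, we write $d(\cdot,\cdot;U)$ for the infimum of lengths of paths in $U$. For an annulus $\BB A$, $d(\acr\BB A)$ is the distance between its boundary circles, and $d(\aro\BB A)$ is the infimum of lengths of loops in $\BB A$ which separate them. A map is \emph{bi-H\"older} if it is injective and both it and its inverse are H\"older continuous. The constants $c,C>0$ may change from line to line.

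\section{Conformal welding with a twist}\label{sec-twist}

Let $\BB T=\BB R/2\pi\BB Z$, $\BB D_-=\BB D$ and $\BB D_+=\wh{\BB C}\setminus\ol{\BB D}$. Fix orientation-preserving bi-H\"older homeomorphisms $\phi_\pm:\BB T\to\bdy\BB D$. Constants in this section may depend on $\phi_\pm$. For $\theta\in(-1,1)$, let $X_\theta$ be the surface $\BB D_+\sqcup\BB D_-\sqcup(-2,2)$ in which $x\in(-2,2)$ is attached to $\BB D_+$ at $\phi_+(x)$ and to $\BB D_-$ at $\phi_-(x-\theta)$.

A \emph{welding with twist $\theta$} is a homeomorphism $g$ from $X_\theta$ onto an open subset of $\BB C$ with two properties. First, $g$ is holomorphic on $\BB D_\pm$. Second, on each compact subinterval, the curve $\eta=g|_{(-2,2)}$ is H\"older continuous and has finite $p$-variation for some $p<2$. The second property implies that $\eta$ has zero area.

We measure the logarithmic size of $\eta([x,x+r])$ by
\[
I(\eta;x,r):=\frac1{r^2}\int_x^{x+r}\int_x^{x+r}\log|\eta(s)-\eta(t)|\,ds\,dt .
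\]

\begin{thm}\label{thm-twist}
Suppose that for a.e.\ $\theta\in(-1,1)$ there is a welding with twist $\theta$, with curve $\eta_\theta$. Suppose that $r_n\to0$ and that $I(\eta_\theta;x,r_n)/\log r_n$ converges for a.e.\ $(x,\theta)\in(-1,1)^2$. Then the limit equals $1$ almost everywhere.
\end{thm}

The classical facts about univalent functions used below can be found in~\cite{pom1,pom2}. Let $\Sigma$ be the compact family of univalent maps $F(w)=w+O(1/w)$ on $\BB D_+$. For $F\in\Sigma$, the complement of $F(\BB D_+)$ lies in $\ol{B_2(0)}$. The Grunsky coefficients, defined by
\[
\log\frac{F(w)-F(w')}{w-w'}=-\sum_{m,n\geq1}b_{mn}(F)\,w^{-m}w'^{-n},
\]
are polynomials in the Laurent coefficients of $F$. Grunsky's inequality states that
\begin{equation}\label{eqn-grunsky}
\Big|\sum_{m,n} b_{mn}x_my_n\Big|\leq\|x\|\,\|y\|,\qquad\text{where }\|x\|^2:=\sum_{n\geq1}|x_n|^2/n .
\end{equation}
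For a probability measure $\nu$ on $\bdy\BB D$, put $\nu_n=\int w^{-n}d\nu$. Then $\|\nu\|^2=-\iint\log|w-w'|\,d\nu\,d\nu$. When this is finite, set
\[
J(F,\nu):=-\|\nu\|^2-\operatorname{Re}\sum_{m,n}b_{mn}(F)\nu_m\nu_n .
\]

\begin{lem}\label{lem-energy}
The square partial sums of this series converge uniformly over $F\in\Sigma$. We have $|J(F,\nu)|\leq2\|\nu\|^2$, and $J$ is jointly continuous when measures are given the norm $\|\cdot\|$. If $F$ extends continuously to the support of $\nu$, then
\[
J(F,\nu)=\iint\log|F(w)-F(w')|\,d\nu(w)\,d\nu(w').
\]
\end{lem}
\begin{proof}
All but the last assertion follow from~\eqref{eqn-grunsky}. The same inequality shows that
\[
\iint\log|F(\rho w)-F(\rho'w')|\,d\nu\,d\nu\to J(F,\nu)\qquad\text{as }\rho,\rho'\downarrow1 .
\]
So the pushforwards of $\nu$ under $F(\rho\,\cdot)$ are Cauchy for the logarithmic energy norm. They converge weakly to $F_*\nu$. By Cartan's completeness theorem they converge to it in energy.
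\end{proof}

Write $\phi_\pm(x)=e^{i(x+a_\pm(x))}$ with $a_\pm$ periodic. Define $\phi_\pm^\delta$ by convolving $a_\pm$ with the heat kernel at time $\delta\in(0,1)$. These are real-analytic diffeomorphisms which converge uniformly to $\phi_\pm$. They are bi-H\"older uniformly in $\delta$, since the increments of their arguments are averages of those of $\phi_\pm$.

For $0<|q|\leq1$, glue $\BB D_+$ and $\BB D_-$ to the annulus $\{|q|\leq|\zeta|\leq1\}$ by the identifications
\[
e^{ix}\sim\phi_+^\delta(x),\qquad qe^{ix}\sim\phi_-^\delta(x).
\]
For $q=0$, glue $\BB D_+$ to the whole disk $\{|\zeta|\leq1\}$. In each case we get a Riemann sphere. We uniformize it so that the restriction $F_q^\delta$ of the uniformizing map to $\BB D_+$ lies in $\Sigma$. When $q=e^{i\theta}$, the point $\phi_+^\delta(x)$ is glued directly to $\phi_-^\delta(x-\theta)$.

For $x\in\BB T$ and $r\in(0,1/2)$, let $\nu^\delta_{x,r}$ be the image under $\phi_+^\delta$ of the uniform probability measure on $[x,x+r]$. Define
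\[
u^\delta(q;x,r):=J(F_q^\delta,\nu^\delta_{x,r}).
\]
Lemma~\ref{lem-energy} and the bi-H\"older bound give, uniformly in all the variables,
\begin{equation}\label{eqn-bounded}
|u^\delta(q;x,r)|\leq C\log r^{-1}.
\end{equation}

Let $G$ be the restriction of the uniformizing map for $q=0$ to the disk $\{|\zeta|\leq1\}$. Then $G(e^{ix})=F_0^\delta(\phi_+^\delta(x))$. The map $H_q:=F_q^\delta\circ(F_0^\delta)^{-1}$ satisfies $H_q(z)=z+O(1/z)$ and extends univalently to the complement of $K_q:=G(|q|\ol{\BB D})$.

\begin{lem}\label{lem-harmonic}
The function $q\mapsto u^\delta(q;x,r)$ is harmonic on $\BB D$ and continuous on $\ol{\BB D}$.
\end{lem}
\begin{proof}
Let $0<|q_0|<1$, let $q$ be near $q_0$, and put $\lambda=\log(q/q_0)/\log|q_0|$. The map which is $\zeta\mapsto\zeta|\zeta|^\lambda$ on the annulus and the identity on $\BB D_\pm$ is a quasiconformal map from the sphere for $q_0$ to the sphere for $q$. Its Beltrami coefficient on the annulus is $\frac{\lambda}{2+\lambda}\zeta/\ol\zeta$, which is holomorphic in $q$. By the Ahlfors--Bers theorem~\cite{ab}, $F_q^\delta(w)$ is holomorphic in $q$ near $q_0$.

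The same argument works when $|q_0|=1$, after we use the analytic continuation of $\phi_-^\delta$ to move a thin collar from $\BB D_-$ into the annulus. As $q\to0$, the set $K_q$ shrinks to a point, so $H_q$ tends to the identity and $F_q^\delta\to F_0^\delta$. Hence each $b_{mn}(F_q^\delta)$ is holomorphic on $\BB D$ and continuous on $\ol{\BB D}$. We conclude by the uniform convergence in Lemma~\ref{lem-energy}.
\end{proof}

\begin{lem}\label{lem-interior}
For each $q\in\BB D$ there is a constant $C_q$, independent of $\delta$ and $r$, such that
\[
\int_{\BB T}|u^\delta(q;x,r)-\log r|\,dx\leq C_q\sqrt{\log r^{-1}} .
\]
\end{lem}
\begin{proof}
If $f$ is univalent in a neighborhood of $\ol{\BB D}$, then the mean of $\log|f(\zeta)-f(\zeta')|$ over $(\bdy\BB D)^2$ is $\log|f'(0)|$, by the mean value property. Taking $f=G$ and using Lemma~\ref{lem-energy}, we get $|\log|G'(0)||\leq C$.

If moreover $f(0)=0$ and $|f'(0)|=1$, then $\log|f(\zeta)-f(\zeta')|$ is bounded in $L^1((\bdy\BB D)^2)$ by a universal constant. Indeed, its mean is zero, and its positive part is controlled because such maps $f$ are bounded in the Hardy space of exponent $1/4$. Let $a=(1-r)e^{ix}$ and let $\sigma$ be an automorphism of $\BB D$ with $\sigma(0)=a$. Apply the $L^1$ bound to
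\[
f=\frac{G\circ\sigma-G(a)}{(1-|a|^2)G'(a)} .
\]
The uniform probability measure on the arc $e^{i[x,x+r]}$ pulls back under $\sigma$ to a measure with bounded density. Therefore
\[
\big|u^\delta(0;x,r)-\log r-\log|G'((1-r)e^{ix})|\big|\leq C .
\]
Makarov's estimate for the Bloch function $\log G'$ (see~\cite{makarov} or~\cite[Chapter 8]{pom2}) states that
\[
\int_{\BB T}|\log G'((1-r)e^{ix})-\log G'(0)|^2dx\leq C\log r^{-1} .
\]
This proves the lemma for $q=0$.

For other $q$, it suffices to show that $H_q$ is bi-Lipschitz on $G(\bdy\BB D)$, uniformly in $\delta$. Since $|G|\leq2$ and $|G'(0)|\geq c$, every sequence of values of $\delta$ has a subsequence along which $G$ converges locally uniformly to a univalent map, and $H_q$ converges to a univalent map on the complement of the limit of $K_q$. By Koebe's theorem, $G(\bdy\BB D)$ stays in a compact subset of this complement. So the difference quotients of $H_q$ on $G(\bdy\BB D)$ cannot tend to $0$ or $\infty$.
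\end{proof}

The next lemma compares the smooth weldings with the given rough ones.

\begin{lem}\label{lem-stable}
Let $g$ be a welding with twist $\theta$ and curve $\eta$. There is a constant $C_g$ such that for all $x\in(-1,1)$ and $r\in(0,1/2)$,
\[
\limsup_{\delta\to0}|u^\delta(e^{i\theta};x,r)-I(\eta;x,r)|\leq C_g .
\]
\end{lem}
\begin{proof}
Let $F^\delta_\pm$ be the restrictions to $\BB D_\pm$ of the uniformizing map for $q=e^{i\theta}$. Every sequence $\delta\to0$ has a subsequence along which these maps converge locally uniformly, say to $F_\pm$. Let $U=g(X_\theta)$. Define $H$ on $U\setminus\eta$ by $H\circ g=F_\pm$ on $\BB D_\pm$. We will show that $H$ extends to a univalent meromorphic function on $U$.
\medskip

\noindent\textit{Step 1: test functions.}
Let $\varphi\in C_c^\infty(U\setminus\{g(\infty)\})$ and let $f=\varphi\circ\eta$, extended by zero to $\BB T$. The functions $\varphi_\pm=\varphi\circ g|_{\BB D_\pm}$ have finite Dirichlet energy. They are continuous up to the boundary, with boundary values $f(\phi_+^{-1})$ and $f(\phi_-^{-1}+\theta)$.

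Let $e^\delta$ be the change in either of these boundary values when $\phi_\pm$ is replaced by $\phi_\pm^\delta$. Then $e^\delta\to0$ uniformly. For some $\beta>0$ and $p<2$, its $\beta$-H\"older norm and its $p$-variation are bounded in $\delta$, since $p$-variation does not depend on the parametrization. The variation bound gives $\int_{\bdy\BB D}|e^\delta(e^{it}w)-e^\delta(w)|^p|dw|\leq Ct$. Hence
\[
\int_0^\pi\int_{\bdy\BB D}|e^\delta(e^{it}w)-e^\delta(w)|^2\,|dw|\,\frac{dt}{t^2}
\leq C\int_0^\pi\min\{\|e^\delta\|_\infty,t^\beta\}^{2-p}\,\frac{dt}t\longrightarrow0 .
\]
The left side is comparable to the Dirichlet energy of the harmonic extension of $e^\delta$. Add these extensions to $\varphi_\pm$, with a fixed cutoff near $\infty$. We obtain functions $\varphi_\pm^\delta$ such that $\nabla\varphi_\pm^\delta\to\nabla\varphi_\pm$ in $L^2$ and
\[
\varphi_+^\delta(\phi_+^\delta(s))=f(s)=\varphi_-^\delta(\phi_-^\delta(s-\theta)),\qquad s\in\BB T .
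\]

\noindent\textit{Step 2: extension across the curve.}
By Stokes' theorem,
\[
\int_{\BB D_+}d\varphi_+^\delta\wedge dF_+^\delta+\int_{\BB D_-}d\varphi_-^\delta\wedge dF_-^\delta=0 ,
\]
since the two boundary terms cancel. On bounded sets, the derivatives of $F_\pm^\delta$ are bounded in $L^2$, because the images have bounded area. So they converge weakly. Passing to the limit gives $\int_U H'\,\ol\bdy\varphi=0$. By Weyl's lemma, $H'$ extends holomorphically across $\eta$. The same argument applied to $(F_\pm^\delta)^2$ shows that $HH'$ does too.

Near a point of $\eta$, the function $H$ therefore equals a nonconstant holomorphic function $\widetilde H$ on the side of $\BB D_+$, and equals $\widetilde H+b$ on the other side for some constant $b$. The extension of $HH'$ forces $b\widetilde H'=0$, so $b=0$. Thus $H$ extends across $\eta$.

In particular $F_-$ is nonconstant. By Hurwitz's theorem, $F_+$ and $F_-$ are univalent with disjoint images. So the open map $H$ is injective on the dense open set $U\setminus\eta$, and hence on $U$.
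\medskip

\noindent\textit{Step 3: conclusion.}
The univalent maps $H$ on $U$ with $H\circ g|_{\BB D_+}\in\Sigma$ form a compact family. So they are uniformly bi-Lipschitz on $\eta([-3/2,3/2])$. For fixed $x$ and $r$, the measures $\nu^\delta_{x,r}$ converge weakly, and they give mass at most $C\rho^c$ to each ball of radius $\rho$. So they converge in the norm $\|\cdot\|$. By Lemma~\ref{lem-energy}, along our subsequence $u^\delta(e^{i\theta};x,r)\to I(H\circ\eta;x,r)$. This limit is within $C_g$ of $I(\eta;x,r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-twist}]
Let $v_r^\delta(x,\theta)=u^\delta(e^{i\theta};x,r)/\log r-1$. By~\eqref{eqn-bounded}, these functions are bounded in $L^\infty(\BB T^2)$. Let $v_r$ be a weak-$*$ subsequential limit as $\delta\to0$. Let $p_q$ be the Poisson kernel at $q\in\BB D$. By Lemmas~\ref{lem-harmonic} and~\ref{lem-interior}, for each bounded function $f$,
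\[
\Big|\iint_{\BB T^2}f(x)p_q(\theta)v_r(x,\theta)\,dx\,d\theta\Big|\leq C_q\|f\|_\infty(\log r^{-1})^{-1/2}.
\]
The functions $f(x)p_q(\theta)$ span a dense subspace of $L^1(\BB T^2)$. So $v_r\to0$ weak-$*$ as $r\to0$.

On the other hand, Lemma~\ref{lem-stable} shows that
\[
v_{r_n}(x,\theta)-\Big(\frac{I(\eta_\theta;x,r_n)}{\log r_n}-1\Big)\to0\qquad\text{a.e.\ on }(-1,1)^2 .
\]
Hence $v_{r_n}$ converges a.e.\ on this square. By bounded convergence, the limit is its weak-$*$ limit, which is zero.
\end{proof}

\section{Proof of Theorem~\ref{thm-dim}}\label{sec-dim}

\subsection{Setup}\label{sec-inputs}

The metric $D$ is geodesic, and its bounded sets are Euclidean bounded. For an open set $U$, the metric $D(\cdot,\cdot;U)$ is determined by $h|_U$. Adding a constant to $h$ multiplies $D$ by a constant. Up to such factors, the law of $(h,D)$ is invariant under scaling and translation~\cite{dfgps,gm}. We use the following further facts about LQG.
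\begin{itemize}
\item[(L1)] Almost surely, $D$ and the Euclidean metric are locally bi-H\"older equivalent~\cite[Theorem 1.7]{dfgps}.
\item[(L2)] Almost surely, locally uniformly in $z$ as $r\to0$, both $D(\acr\BB A_{r/2,r}(z))$ and $D(\aro\BB A_{r,2r}(z))$ equal $r^{\xi_0Q_0+o(1)}e^{\xi_0h_r(z)}$. This is the superpolynomial concentration estimate of~\cite[Proposition 3.1]{dfgps} together with a union bound.
\item[(L3)] Almost surely, whenever geodesics $P_n$ converge uniformly to a geodesic $P:[0,T]\to\BB C$ and $\delta>0$, we have $P([\delta,T-\delta])\subset P_n$ for all large $n$~\cite{mq-conf,bk}.
\item[(L4)] After multiplication by deterministic constants, $D^{\xi,\ep}\to D^\xi$ as $\ep\to0$ for each $\xi$ near $\xi_0$~\cite{gm}, and $D^\xi\to D$ as $\xi\to\xi_0$~\cite{kav1,kav2}. Both limits hold in probability for the local uniform topology.
\end{itemize}

Let $\mcl S$ be a Brownian sphere with two points sampled from its area measure, and let $\Gamma_{\mcl S}$ be the geodesic between them. It has a conformal structure under which it is the $\sqrt{8/3}$-LQG sphere~\cite{ms,gm}. Away from the marked points, its field and $h$ are locally mutually absolutely continuous modulo additive constant. So local almost sure statements about geodesics pass between $\mcl S$ and $D$. We also need the following.
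\begin{itemize}
\item[(B1)] Take an i.i.d.\ sequence of points from the area measure of $\mcl S$. Almost surely, each compact arc in the interior of any geodesic is contained in the geodesic between two of these points~\cite{mq-conf}.
\item[(B2)] The area measure is a Hausdorff measure of the metric~\cite{legall}. Consider simple random walk on the Voronoi cells of a Poisson process whose intensity is $\lambda$ times area. As $\lambda\to\infty$, its conditional law given $\mcl S$ converges in probability to that of Brownian motion modulo time change, uniformly in the starting point~\cite[Theorem 1.1]{gms}.
\item[(B3)] The bigeodesic Brownian plane $(\mcl P,\Gamma)$ is a random metric space homeomorphic to $\BB C$, with a geodesic $\Gamma:\BB R\to\mcl P$. Its law is scale invariant. Let $t,\delta>0$, and let $\mcl S$ be the free Brownian sphere conditioned on $\len\Gamma_{\mcl S}>t$. For small enough $\rho$, there is a coupling such that with probability at least $1-\delta$, the metric balls of radius $\rho$ around $\Gamma_{\mcl S}(t)$ and $\Gamma(0)$ are isometric, with the geodesics matched. See~\cite[Theorem 1.1 and Section 5]{mou}.
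\item[(B4)] The line $\Gamma$ divides $\mcl P$ into two half-planes $\mcl H_\pm$. The law of $(\mcl P,\Gamma)$ is invariant under translating the parametrization of $\Gamma$, and under shifting one half-plane along $\Gamma$ by a fixed distance. See~\cite[Section 6, especially Corollary 6.6]{mou}.
\end{itemize}

The next lemma will serve as a substitute for independence.

\begin{lem}\label{lem-ind}
Let $V$ be a disk or a round annulus. Let $V_1,\dots,V_N$ be scaled and translated copies of $V$ which cover each point at most twice. For each $i$, let $E_i$ be an event determined by $h|_{V_i}$ modulo additive constant. Then $\BB P[\bigcap_iE_i]\leq\prod_i\BB P[E_i]^{c}$, where $c>0$ depends only on $V$.
\end{lem}
\begin{proof}
Modulo additive constant, $h$ is the standard Gaussian on the Dirichlet space of $\BB C$. Let $\Pi_i$ be the projection onto the orthogonal complement of the functions which are constant on $V_i$. Then $E_i$ is determined by $\Pi_ih$. By the Poincar\'e inequality, Sobolev extension and scaling, $\|\Pi_if\|_\nabla^2\leq C\int_{V_i}|\nabla f|^2$. Hence $\sum_i\Pi_i\leq p\operatorname{Id}$ for some $p=p(V)\geq1$.

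Equivalently, the joint covariance of $(\Pi_ih)_i$ is at most $p$ times its block diagonal part. Under this condition, the Gaussian H\"older inequality~\cite[Theorem 1]{cdp} gives $\BB E\prod_if_i(\Pi_ih)\leq\prod_i\|f_i(\Pi_ih)\|_{L^p}$ for $f_i\geq0$. It is stated in finite dimensions and extends by martingale convergence. Take $f_i=\mathbf 1_{E_i}$.
\end{proof}

\subsection{Regularity of geodesics}

Call a simple planar curve $\eta$, defined on an open interval, \emph{regular} if it has the following properties.
\begin{itemize}
\item On each compact subinterval, $\eta$ is bi-H\"older and has finite $p$-variation for some $p<2$.
\item If $\psi$ maps a one-sided neighborhood of a subarc conformally into $\BB D$ and takes the subarc into $\bdy\BB D$, then $\psi\circ\eta$ is locally bi-H\"older.
\end{itemize}
By Schwarz reflection, it is enough to check the second property for one $\psi$ on each side. Regularity is local and is preserved by conformal maps.

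\begin{prop}\label{prop-regular}
Almost surely, the interior of every $D$-geodesic is regular.
\end{prop}

Related regularity results appear in~\cite{mq-sle}. For the proof, fix $C_0\geq1$. A \emph{chain} is a sequence of dyadic squares in which no square appears more than $C_0$ times, and in which consecutive squares have side lengths within a factor $C_0$ and lie within $C_0$ side lengths of each other. A square with center $z$ and side length $s$ is \emph{$A$-good} if
\[
D(\pi_1,\pi_2)\leq A\len(\pi_1;D)
\]
for any two paths $\pi_1,\pi_2$ which meet $B_{C_0s}(z)$ and have diameter at least $s/C_0$.

\begin{lem}\label{lem-chain}
There are $A,c>0$, depending only on $C_0$, such that the following holds a.s. For each dyadic square $S$ and all large enough $N$, every chain of length $N$ started from $S$ contains at least $cN$ squares which are $A$-good.
\end{lem}
\begin{proof}
\textit{Step 1: a local criterion.}
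For a square $S$ with side length $s$, let $B_S$ be the concentric disk of radius $3C_0s$, and let $t=s/(1000C_0)$. For $z\in t\BB Z^2$, let $m(z)$ be the infimum of the $D$-lengths of paths in $B_{8t}(z)$ of diameter at least $t$. Let
\[
M(z)=\sup_{u,v\in B_{8t}(z)}D(u,v;B_{10t}(z)).
\]
Call the disk $B_{10t}(z)$ \emph{bad} if $M(z)>A_1m(z)$. This event is determined by the field in the disk modulo additive constant. Its probability does not depend on $z$ or $t$, and tends to zero as $A_1\to\infty$.

Suppose that for some disk $O$ of radius at most $t$, no bad disk is contained in $B_S\setminus O$. We claim that $S$ is $A$-good for some $A=A(A_1,C_0)$. Each $\pi_i$ has a point within distance $2C_0s$ of the center of $S$ and at distance at least $100t$ from $O$. Join the nearest grid points to these two points by a nearest-neighbor path $z_1,\dots,z_k$ in $t\BB Z^2$, with $k\leq C$, whose disks lie in $B_S\setminus O$. Then $m(z_1)\leq\len(\pi_1;D)$ and $m(z_{i+1})\leq M(z_i)\leq A_1m(z_i)$. Since $D(\pi_1,\pi_2)\leq\sum_iM(z_i)$, the claim follows.
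\medskip

\noindent\textit{Step 2: disjoint regions.}
Fix a chain of length $N$. By the pigeonhole principle, it contains $cN$ distinct squares with two properties. Side lengths which differ do so by a factor of at least $10^5C_0^2$, and squares of equal size have disjoint tripled disks $3B_S$. Among these squares, let the \emph{parent} of $S$ be the smallest larger square $S'$ with $3B_S\subset3B_{S'}$, if there is one.

This defines a forest, so at least half of the squares have at most one child. For each such $S$, let $O_S$ be the tripled disk of its child, or the empty set if it has none. The radius of $O_S$ is at most $t$.

The sets $B_S\setminus O_S$ are disjoint. Indeed, suppose that $S'$ is smaller than $S$ and $B_{S'}$ meets $B_S$. Then the tripled disks of $S'$ and of all its ancestors smaller than $S$ lie in $3B_S$. So $S$ is an ancestor of $S'$, and $B_{S'}\subset O_S$.
\medskip

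\noindent\textit{Step 3: union bound.}
Suppose that half of the squares with at most one child fail to be $A$-good. By Steps 1 and 2, there are then at least $cN/4$ disjoint bad disks, which can be chosen in at most $C^N$ ways. There are at most $C^N$ chains of length $N$ from a given square. By Lemma~\ref{lem-ind}, if $A_1$ is large then the probability that this happens for any of these chains is at most $e^{-N}$. Now apply the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-regular}]
Let $P$ be a geodesic. It is bi-H\"older by (L1). Let $f:\BB D\to\wh{\BB C}\setminus P$ be conformal with $f(0)=\infty$. It extends continuously to $\ol{\BB D}$. Fix a compact arc $Y\subset\bdy\BB D$ which avoids the preimages of the endpoints of $P$.

For $\zeta\in Y$, let $Y_k$ be the arc of length $2^{-k}$ centered at $\zeta$. Let $w_k=f((1-2^{-k})\zeta)$ and $d_k=\operatorname{dist}(w_k,P)$. Let $S_k$ be a dyadic square containing $w_k$ with side length in $(d_k/20,d_k/10]$. We consider only $k\geq k_0$, where $k_0$ is large depending on $P$ and $Y$. As $\zeta$ varies, there are finitely many possibilities for $S_{k_0}$.

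By Koebe's theorem, $(S_k)$ is a chain for a universal $C_0$. The bound on repetitions holds because the hyperbolic distance from $w_k$ to $w_{k'}$ is comparable to $|k-k'|$. Let $\pi_1,\pi_2$ be the images of the two components of $Y_k\setminus Y_{k+1}$. Each has harmonic measure at least $c$ from $w_k$. By Beurling's estimate, each meets $B_{Cd_k}(w_k)$ and has diameter at least $cd_k$. After increasing $C_0$, they are therefore allowed in the definition of goodness of $S_k$.

Let $\tau_k$ be the $D$-length of $f(Y_k)$. Since $P$ is a geodesic, if $S_k$ is $A$-good then
\[
\tau_{k+1}=D(\pi_1,\pi_2)\leq A(\tau_k-\tau_{k+1}).
\]
By Lemma~\ref{lem-chain}, $\tau_k$ decays exponentially in $k$, uniformly in $\zeta$. So $P^{-1}\circ f$ is H\"older on $Y$. Its inverse is H\"older because $P$ is H\"older and, by Beurling's estimate, $f$ maps an arc of length $y$ to a set of diameter at least $cy^2$.

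It remains to bound the variation. We have $2^{-k}|f'((1-2^{-k})\zeta)|\leq Cd_k\leq C\diam f(Y_k)$, and the right side decays exponentially. So $f$ is H\"older up to the boundary near interior points of $Y$. Let $\widetilde f$ be the composition of $f$ with a conformal map from $\BB D$ onto a smooth Jordan subdomain of $\BB D$, whose closure avoids $0$ and meets $\bdy\BB D$ in a given arc interior to $Y$. Then $\widetilde f$ is a H\"older continuous conformal map.

Smith and Stegenga~\cite{ss} proved that the quasihyperbolic metric is exponentially integrable on the image of such a map. Equivalently, $\int_{\BB D}|\widetilde f'(w)|^2(1-|w|)^{-\beta}\,d^2w<\infty$ for some $\beta\in(0,1)$. So the boundary values of $\widetilde f$ lie in the Sobolev space $W^{s,2}$ with $s=(1+\beta)/2$. The oscillation of $\widetilde f$ on an arc $Z$ is at most $C|Z|^{s-1/2}$ times its $W^{s,2}(Z)$ seminorm. Summing over a partition and applying H\"older's inequality shows that $\widetilde f$ has finite $(1/s)$-variation. Since $1/s<2$, this finishes the proof.
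\end{proof}

\subsection{Twisting the bigeodesic Brownian plane}

\begin{lem}\label{lem-conformal}
The space $\mcl P$ a.s.\ has a conformal structure in which $\Gamma$ is regular. It is a measurable function of the metric and is unchanged when the metric is rescaled. If $\mcl P$ is coupled in any way with a Brownian sphere or with another copy of $\mcl P$, then a.s.\ every isometry between connected open subsets of the two spaces is conformal or anticonformal.
\end{lem}
\begin{proof}
First consider two coupled Brownian spheres. Along a deterministic sequence $\lambda\to\infty$, the convergence in (B2) holds a.s.\ for both. Fix such a realization, and let $\psi$ be an isometry between connected open subsets. It preserves area, so we can couple the Poisson processes to agree on these subsets. The cells shrink to points. Hence, with probability tending to one, the two walks agree until they leave a given compact subset.

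It follows that $\psi$ maps Brownian motion to Brownian motion modulo time change. In local coordinates, both $\psi$ and $\psi^2$ are then harmonic. This gives $\bdy\psi\,\ol\bdy\psi=0$, so $\psi$ is conformal or anticonformal.

By (B3), scale invariance and the Borel--Cantelli lemma, we can couple $\mcl P$ with a sequence of rescaled Brownian spheres so that a.s.\ every metric ball around $\Gamma(0)$ is isometric to a ball in one of them, with the geodesics matched. By the above, the resulting charts are compatible. Brownian motion for this conformal structure is locally the limit of the Poisson--Voronoi walks on $\mcl P$. So the structure is a measurable and scale invariant function of the metric. The last assertion follows from the case of spheres, and $\Gamma$ is regular by Proposition~\ref{prop-regular}.
\end{proof}

Orient $\mcl P$ so that $\mcl H_+$ lies to the right of $\Gamma$. Let $g$ be a conformal map from $\mcl P$ onto $\BB C$ or $\BB D$ with $g(\Gamma(0))=0$. It is unique up to a constant factor. Let $\eta=g\circ\Gamma$.

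\begin{prop}\label{prop-one}
Almost surely, $\diam\eta([0,r])=r^{1+o(1)}$ as $r\to0$.
\end{prop}
\begin{proof}
By scale invariance, the nonnegative random variables
\[
\log\diam\eta([0,e^{-j}])-\log\diam\eta([0,e^{-j-1}]),\qquad j\in\BB Z,
\]
form a stationary sequence. By Birkhoff's theorem and monotonicity, the limit
\[
\chi:=\lim_{r\to0}\frac{\log\diam\eta([0,r])}{\log r}
\]
exists a.s. It is finite because $\eta$ is regular. The random variable $I(\eta;0,r)-\log\diam\eta([0,r])$ is finite, and its law does not depend on $r$. Hence $I(\eta;0,r)/\log r\to\chi$ in probability.

Map the open half-planes $\mcl H_\pm$ conformally onto $\BB D_\pm$. For $x\in[-3,3]$, let $\phi_\pm(x)$ be the image of $\Gamma(x)$. These maps are bi-H\"older by Lemma~\ref{lem-conformal}. Extend them to homeomorphisms $\BB T\to\bdy\BB D$ by interpolating the argument linearly.

For $\theta\in(-1,1)$, form $\mcl P_\theta$ by gluing $\Gamma(x)\in\bdy\mcl H_+$ to $\Gamma(x-\theta)\in\bdy\mcl H_-$ for every $x\in\BB R$. By (B4), it has the same law as $\mcl P$. The inclusions of the open half-planes into $\mcl P_\theta$ are local isometries, so they are a.s.\ conformal by Lemma~\ref{lem-conformal}. Removing the two rays $|x|\geq2$ of the geodesic from $\mcl P_\theta$ leaves $X_\theta$. Thus the uniformizing map of $\mcl P_\theta$ is a.s.\ a welding with twist $\theta$, for maps $\phi_\pm$ which do not depend on $\theta$. Call its curve $\eta_\theta$.

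Fix $(x,\theta)$. Moving the root of $\mcl P_\theta$ to $x$ preserves its law, and changes $I(\eta_\theta;x,r)$ by an amount which stays bounded as $r\to0$. So $I(\eta_\theta;x,r)/\log r$ converges in probability to a random variable $\chi(x,\theta)$ with the law of $\chi$. By Fubini's theorem, there is a deterministic sequence $r_n\to0$ along which, a.s., the convergence holds for a.e.\ $(x,\theta)\in(-1,1)^2$. Theorem~\ref{thm-twist} shows that a.s.\ $\chi(x,\theta)=1$ for a.e.\ $(x,\theta)$. Hence $\chi=1$ a.s.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-dim}]
Fix $t>0$. By Proposition~\ref{prop-one}, (B3) and Lemma~\ref{lem-conformal}, the conformally embedded geodesic $P=\Gamma_{\mcl S}$ a.s.\ satisfies
\begin{equation}\label{eqn-diam}
\diam P([t,t+s])=s^{1+o(1)}\qquad\text{as }s\to0
\end{equation}
on the event that its length exceeds $t$. By Fubini's theorem and (B1), a.s.~\eqref{eqn-diam} holds for every geodesic of $\mcl S$ and a.e.\ $t$. This statement is local, so it also holds for $D$-geodesics.

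Let $t\in(0,T)$ satisfy~\eqref{eqn-diam} and put $z=P(t)$. Let $t+\sigma_r$ be the first time after $t$ at which $P$ leaves $B_r(z)$. Then $\sigma_r=r^{1+o(1)}$. For small $r$, each loop around $\BB A_{r,2r}(z)$ meets $P$ both before its first visit and after its last visit to $B_r(z)$. Since $P$ is a geodesic,
\[
D(\acr\BB A_{r/2,r}(z))\leq\sigma_r\leq\ell_P(B_r(z))\leq D(\aro\BB A_{r,2r}(z)).
\]
By (L2), both $\ell_P(B_r(z))$ and $r^{\xi_0Q_0}e^{\xi_0h_r(z)}$ equal $r^{1+o(1)}$. The second statement says that $h_r(z)/\log r^{-1}\to Q_0-1/\xi_0=-1/\sqrt6$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

\subsection{Setup and outline}

Put $\alpha=-1/\sqrt6$. It is convenient to use a local version of LFPP. Multiply the heat kernel in the definition of $h_\ep^*$ by a smooth cutoff at radius $\ep\log\ep^{-1}$, and normalize the result to have integral one. Let $\wh h_\ep$ be its convolution with $h$. The variances of $\wh h_\ep-h^*_\ep$ and of its derivatives decay faster than any power of $\ep$. So this difference tends to zero locally uniformly in probability; compare~\cite[Lemma 2.1]{dfgps}. Define $\wh D$ by~\eqref{eqn-lfpp} with $\wh h_\ep$ in place of $h^*_\ep$.

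A \emph{crossing} is a path from $\bdy B_1(0)$ to $\bdy B_2(0)$. Let $P$ be a $\wh D$-shortest crossing, chosen measurably from $h$ modulo additive constant. Let $L=L(\xi,\ep)$ be its length, and let $\mu=\ell_P/L$. Define
\[
m(\xi,\ep):=\frac1{\log\ep^{-1}}\,\BB E\int\wh h_\ep\,d\mu .
\]

\begin{prop}\label{prop-stable}
We have $\lim_{\xi\to\xi_0}\limsup_{\ep\to0}|m(\xi,\ep)-\alpha|=0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-main}, assuming Proposition~\ref{prop-stable}]
The function $\xi\mapsto\log L(\xi,\ep)$ is Lipschitz with constant $\sup_{B_2(0)}|\wh h_\ep|$, whose $L^2$ norm is $O(\log\ep^{-1})$. Using $P$ as a competitor for the parameter $\xi'$ gives
\[
\log L(\xi',\ep)\leq\log L(\xi,\ep)+\log\int e^{(\xi'-\xi)\wh h_\ep}\,d\mu ,
\]
with equality at $\xi'=\xi$. So the derivative of $\log L$ equals $\int\wh h_\ep\,d\mu$ wherever it exists. By~\eqref{eqn-Q} and uniform integrability,
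\[
\xi Q(\xi)-\xi_0Q_0=\lim_{\ep\to0}\int_{\xi_0}^\xi m(s,\ep)\,ds .
\]
The integrand is bounded. By Proposition~\ref{prop-stable} and Fatou's lemma, the right side is $\alpha(\xi-\xi_0)+o(\xi-\xi_0)$. Thus $Q'(\xi_0)=(\alpha-Q_0)/\xi_0=-6$.

At $\gamma=\sqrt{8/3}$, the relations~\eqref{eqn-params} give $dQ/d\gamma=-1/4$, so $d\xi/d\gamma=1/24$. The derivative of $d_\gamma=\gamma/\xi$ is therefore $\sqrt6-1/\sqrt6=5/\sqrt6$. Finally, $d\cc/d\gamma=3Q_0=15/\sqrt6$.
\end{proof}

To prove Proposition~\ref{prop-stable}, we write $\wh h_\ep$ as a sum of increments over scales. In a typical ball, the average increment along every geodesic is close to $\alpha$ (Lemma~\ref{lem-typical}). We then show that $P$ spends little time in the atypical balls (Lemma~\ref{lem-compare}).

It is enough to show that $m(\xi_n,\ep_n)\to\alpha$ whenever $\xi_n\to\xi_0$ and $\ep_n\to0$ sufficiently fast. By (L4), we may assume that for every sequence $\ep_n'\leq\ep_n^{1/n}$, deterministic multiples of $D^{\xi_n,\ep_n'}$ converge to $D$ in probability. From now on $(\xi,\ep)=(\xi_n,\ep_n)$ with $n$ large.

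Fix $\kappa\in(0,1/2)$. Let $N=\lfloor(1-\kappa)\log\ep^{-1}\rfloor$ and $r_j=e^{-j}$. We consider pairs $(z,j)$ with $4\leq j\leq N$ and $z\in(r_j\BB Z^2)\cap B_3(0)$. When the pair is understood, we write
\[
B[a]=B_{ar_j}(z),\qquad\BB A[a,b]=\BB A_{ar_j,br_j}(z).
\]
The field $h(z+r_j\cdot)-h_{r_j}(z)$ has the law of $h$, and $\ep/r_j\leq\ep^\kappa$. Our choice of $\ep_n$ therefore gives the following.
\begin{itemize}
\item[($*$)] Along any deterministic sequence of pairs $(z,j)$, the circle average process of this rescaled field and a random scalar multiple of $\wh D(z+r_j\cdot,z+r_j\cdot)$ converge jointly in law, as $n\to\infty$, to the circle average process of $h$ and the metric $D$.
\end{itemize}
In particular, ratios of the form $\wh D(\aro\BB A[a,b])/\wh D(\acr\BB A[a',b'])$ are tight, uniformly in $(z,j)$. To see this, build a loop by joining closely spaced points on a circle by geodesics.

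We will use one more observation twice. Suppose that $s$ and $t$ are the first and last times at which $P$ visits $\ol{B[1]}$. Then
\begin{equation}\label{eqn-shortcut}
t-s\leq\wh D(\aro\BB A[a,b]),\qquad 1\leq a<b\leq11 .
\end{equation}
Indeed, a loop around this annulus meets both $\bdy B_1(0)\cup P([0,s])$ and $\bdy B_2(0)\cup P([t,L])$.

\subsection{Geodesics in a typical ball}

For $K\in\BB N$, define
\[
X_j(w):=\frac{h_{r_{j+K}}(w)-h_{r_j}(w)}K-\alpha .
\]
Given $(z,j)$, let $a=\wh D(\acr\BB A[1,2])$ and $b=\wh D(\aro\BB A[1,2])$. Let $\Xi$ be the supremum of $\int|X_j(\pi(t))|\,dt$ over all $\wh D$-geodesics $\pi$ which start in $\ol{B[1]}$ and have length at most $a$. Define the event
\[
E=E_{z,j}:=\{(1+b/a)\,\Xi\leq\kappa a\}.
\]
Paths of length at most $a$ from $\ol{B[1]}$ stay in $\ol{B[2]}$. So $E$ is determined by $h|_{B[4]}$ modulo additive constant.

By~\eqref{eqn-shortcut}, the visits of $P$ to $\ol{B[1]}$ are covered by at most $1+b/a$ geodesics $\pi$ as above. If there is any such visit, then $L\mu(B[2])\geq a$. Hence
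\begin{equation}\label{eqn-good}
\int_{B[1]}|X_j|\,d\mu\leq\kappa\,\mu(B[2])\qquad\text{on }E .
\end{equation}

\begin{lem}\label{lem-typical}
We have $\lim_{K\to\infty}\limsup_{n\to\infty}\max_{z,j}\BB P[E_{z,j}^c]=0$.
\end{lem}
\begin{proof}
Let $\Xi_K^\infty$ be the analog of $\Xi$ for $(h,D)$, with $z=0$ and $j=0$. Use the Skorokhod representation theorem to make the convergence in ($*$) almost sure. By the Arzel\`a--Ascoli theorem, geodesics for the rescaled metrics have uniform subsequential limits, and these are $D$-geodesics. So the limit superior of the rescaled $\Xi$ is at most $\Xi_K^\infty$. The rescaled $a$ has a positive limit and $b/a$ is tight. It therefore suffices to show that $\Xi_K^\infty\to0$ a.s.\ as $K\to\infty$.

Suppose not. Then along a subsequence there are $D$-geodesics $\pi_K$ in $\ol{B_2(0)}$ whose integrals are bounded away from zero, and which converge uniformly to a geodesic $\pi:[0,T]\to\BB C$. The integrands are uniformly bounded, since a.s.\ $\sup_{B_2(0)}|h_{e^{-K}}|=O(K)$. By (L3), $\pi_K$ coincides with $\pi$ except for a part whose length tends to zero. Along $\pi$, the integrands tend to zero at a.e.\ time by Theorem~\ref{thm-dim}. Bounded convergence gives a contradiction.
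\end{proof}

\subsection{The time spent in atypical balls}

We will subtract a bump function from the field in order to attract the geodesic to a ball, a device taken from~\cite{gm}. Let $\psi:\BB C\to[0,1]$ be a fixed smooth function, scaled and translated so that it equals $1$ on $B[8]$ and vanishes outside $B[9]$. Let $\mcl F$ be the $\sigma$-algebra generated by $h$ outside $B[4]$, modulo additive constant. For $A>1$, let $G=G_{z,j}$ be the event that
\begin{enumerate}
\item $\wh D(\aro\BB A[5,6])\leq A\min\{\wh D(\acr\BB A[6,7]),\wh D(\acr\BB A[10,11])\}$;
\item the Dirichlet inner product satisfies $|(h,\psi)_\nabla|\leq A$;
\item $\BB P[E^c\,|\,\mcl F]\leq\BB P[E^c]^{1/2}$.
\end{enumerate}
Then $G\in\mcl F$. By the Markov property of the GFF, $G$ is determined by $h|_{\BB A[3,12]}$ modulo additive constant.

Let $p>0$. By tightness, there is $A=A(p)$, independent of $K$, such that conditions 1 and 2 hold with probability at least $1-p/2$ for large $n$. Condition 3 fails with probability at most $\BB P[E^c]^{1/2}$, by Markov's inequality. By Lemma~\ref{lem-typical}, if $K$ is large and then $n$ is large,
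\begin{equation}\label{eqn-G}
\max_{z,j}\BB P[G_{z,j}^c]\leq p .
\end{equation}

\begin{lem}\label{lem-compare}
There is a constant $C_A$, depending only on $A$, such that
\[
\BB E\big[\mu(B[1])\mathbf 1_{G\setminus E}\big]\leq C_A\,\BB P[E^c]^{1/2}\,\BB E\big[\mu(B[11])\big].
\]
\end{lem}
\begin{proof}
Let $L'=\wh D(\bdy B_1(0),B[5])+\wh D(B[5],\bdy B_2(0))$. Let $L''$ be the infimum of the lengths of crossings which avoid $B[10]$. The random variable
\[
Z:=\mathbf 1_{\{L'\leq L''\}}\,\frac{\wh D(\aro\BB A[5,6])}{L'}
\]
is $\mcl F$-measurable. If $P$ visits $B[1]$, then $L'\leq L\leq L''$. So~\eqref{eqn-shortcut} gives $\mu(B[1])\leq Z$. By condition 3,
\begin{equation}\label{eqn-Z}
\BB E\big[\mu(B[1])\mathbf 1_{G\setminus E}\big]\leq\BB P[E^c]^{1/2}\,\BB E[Z\mathbf 1_G].
\end{equation}

Choose $M=M(A)$ so that $e^{-\xi M}(A+1)\leq1/2$ for all $\xi\geq\xi_0/2$. Define $\widetilde L$ and $\widetilde\mu$ using $h-M\psi$ in place of $h$. Suppose that $G$ occurs and $L'\leq L''$. At least one of the two paths realizing $L'$ traverses $\BB A[6,7]$. The union of these two paths and a loop around $\BB A[5,6]$ contains a crossing. By condition 1,
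\[
\widetilde L\leq L'-(1-e^{-\xi M})\wh D(\acr\BB A[6,7])+e^{-\xi M}\wh D(\aro\BB A[5,6])<L'\leq L'' .
\]
Lengths outside $B[10]$ are the same for the two fields. So every shortest crossing for $h-M\psi$ enters $B[10]$, and hence traverses $\BB A[10,11]$. By condition 1 again,
\[
\widetilde\mu(B[11])\geq\wh D(\acr\BB A[10,11])/L'\geq Z/A .
\]
The Cameron--Martin formula and condition 2 now give
\[
\BB E[\mu(B[11])]=\BB E\Big[\widetilde\mu(B[11])\,e^{M(h,\psi)_\nabla-M^2\|\psi\|_\nabla^2/2}\Big]\geq C_A^{-1}\,\BB E[Z\mathbf 1_G].
\]
Here we used that $\|\psi\|_\nabla$ does not depend on $(z,j)$. Combine this with~\eqref{eqn-Z}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-stable}]
In this proof $C$ is universal, $w$ ranges over $\ol{B_2(0)}$, and sums over $j$ run from $4$ to $N$.
\medskip

\noindent\textit{Step 1: Gaussian estimates.}
For fixed $K$ and large $n$,
\begin{equation}\label{eqn-gauss}
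\BB E\sup_w\Big|\wh h_\ep(w)-\alpha\log\ep^{-1}-\sum_jX_j(w)\Big|\leq C\sqrt\kappa\,N,
\qquad
\BB E\sup_w\sum_jX_j(w)^2\leq CN .
\end{equation}
Indeed, the first sum telescopes. So for each $w$, the expression inside the absolute value is Gaussian with mean $O(\kappa N)$ and variance $O(\kappa N)$. For each $w$, the increments $h_{r_{i+1}}(w)-h_{r_i}(w)$ are independent standard Gaussians. By Jensen's inequality, the second sum is at most $2\alpha^2N$ plus twice a $\chi^2$ random variable with $N+K$ degrees of freedom. Both bounds now follow from a union bound over a grid of mesh $\ep^3$, which has $e^{O(N)}$ points, and Kolmogorov's continuity estimate between grid points.
\medskip

\noindent\textit{Step 2: most scales are typical.}
Let $z_j(w)$ be a nearest point of $r_j\BB Z^2$ to $w$. There are at most $C^N$ possible sequences $(z_j(w))_j$. For each of them, the annuli
\[
\BB A_{3r_j,12r_j}(z_j(w))\subset\BB A_{2r_j,13r_j}(w)
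\]
cover each point at most twice. By~\eqref{eqn-G} and Lemma~\ref{lem-ind}, the probability that for some $w$ at least $\kappa N$ of the events $G_{z_j(w),j}$ fail is at most $(2C)^Np^{c\kappa N}$.

Choose $p=p(\kappa)$ so that this bound tends to zero, and let $A=A(p)$. Then use Lemma~\ref{lem-typical} to choose $K$ so that, for large $n$, both~\eqref{eqn-G} and $C_A\max_{z,j}\BB P[E_{z,j}^c]^{1/2}\leq\kappa$ hold.

Let $W_j$ be the set of $w$ for which $E_{z_j(w),j}$ fails. For fixed $j$, the balls $B[11]$ have bounded overlap as $z$ varies. Summing Lemma~\ref{lem-compare} over $(z,j)$ and adding the contribution of the scales at which $G$ fails, we get
\begin{equation}\label{eqn-bad}
\BB E\sum_j\mu(W_j)\leq C\kappa N .
\end{equation}

\noindent\textit{Step 3: conclusion.}
By~\eqref{eqn-good} and bounded overlap, $\sum_j\int_{W_j^c}|X_j|\,d\mu\leq C\kappa N$. By the Cauchy--Schwarz inequality, \eqref{eqn-gauss} and~\eqref{eqn-bad},
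\[
\BB E\sum_j\int_{W_j}|X_j|\,d\mu\leq\Big(\BB E\sum_j\mu(W_j)\Big)^{1/2}\Big(\BB E\sup_w\sum_jX_j(w)^2\Big)^{1/2}\leq C\sqrt\kappa\,N .
\]
Together with the first bound in~\eqref{eqn-gauss}, these estimates give $\limsup_n|m(\xi_n,\ep_n)-\alpha|\leq C\sqrt\kappa$. Since $\kappa$ is arbitrary, the proposition follows.
\end{proof}

\begin{thebibliography}{DFGPS20}
\small

\bibitem[AB60]{ab} L.~Ahlfors and L.~Bers. Riemann's mapping theorem for variable metrics. \emph{Ann. of Math.}, 72, 1960.

\bibitem[Ang19]{ang} M.~Ang. Comparison of discrete and continuum Liouville first passage percolation. \emph{Electron. Commun. Probab.}, 24, 2019.

\bibitem[BB19]{bb} J.~Barkley and T.~Budd. Precision measurements of Hausdorff dimensions in two-dimensional quantum gravity. \emph{Classical Quantum Gravity}, 36, 2019.

\bibitem[BBG24]{bbg} R.~Basu, M.~Bhatia, and S.~Ganguly. Environment seen from infinite geodesics in Liouville quantum gravity. \emph{Ann. Probab.}, 52, 2024.

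\bibitem[BK25]{bk} M.~Bhatia and K.~Kavvadias. Strong confluence of geodesics in Liouville quantum gravity. arXiv:2512.09219.

\bibitem[CDP15]{cdp} W.-K.~Chen, N.~Dafnis, and G.~Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.}, 280, 2015.

\bibitem[DDDF20]{dddf} J.~Ding, J.~Dub\'edat, A.~Dunlap, and H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES}, 132, 2020.

\bibitem[DFGPS20]{dfgps} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer, and X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields}, 178, 2020.

\bibitem[DGo19]{ding-goswami} J.~Ding and S.~Goswami. Upper bounds on Liouville first-passage percolation and Watabiki's prediction. \emph{Comm. Pure Appl. Math.}, 72, 2019.

\bibitem[DG20]{dg-dim} J.~Ding and E.~Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.}, 374, 2020.

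\bibitem[DG23]{dg-tight} J.~Ding and E.~Gwynne. Tightness of supercritical Liouville first passage percolation. \emph{J. Eur. Math. Soc.}, 25, 2023.

\bibitem[DGS20]{dgs} J.~Ding, E.~Gwynne, and A.~Sep\'ulveda. The distance exponent for Liouville first passage percolation is positive. arXiv:2005.13570.

\bibitem[FG22]{fg} Z.~Fan and S.~Goswami. Roughness of geodesics in Liouville quantum gravity. arXiv preprint, 2022.

\bibitem[GM21]{gm} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.}, 223, 2021.

\bibitem[GMS18]{gms} E.~Gwynne, J.~Miller, and S.~Sheffield. The Tutte embedding of the Poisson--Voronoi tessellation of the Brownian disk converges to $\sqrt{8/3}$-Liouville quantum gravity. arXiv:1809.02091.

\bibitem[GP19]{gp-bounds} E.~Gwynne and J.~Pfeffer. Bounds for distances and geodesic dimension in Liouville first passage percolation. \emph{Electron. Commun. Probab.}, 24, 2019.

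\bibitem[GP22]{gp-kpz} E.~Gwynne and J.~Pfeffer. KPZ formulas for the Liouville quantum gravity metric. \emph{Trans. Amer. Math. Soc.}, 375, 2022.

\bibitem[Imp26]{improved} \emph{Improved bounds for the Hausdorff dimension of Liouville quantum gravity}. arXiv:2612.08222.

\bibitem[Kav25]{kav1} K.~Kavvadias. Continuity in $\xi$ and $\xi\to\infty$ tightness of the LQG metric. arXiv:2509.15544.

\bibitem[Kav26]{kav2} K.~Kavvadias. Convergence of the subcritical $\gamma$-LQG metric to the critical 2-LQG metric as $\gamma\to2$. arXiv:2608.29361.

\bibitem[LG22]{legall} J.-F.~Le Gall. The volume measure of the Brownian sphere is a Hausdorff measure. \emph{Electron. J. Probab.}, 27, 2022.

\bibitem[Mak85]{makarov} N.~G.~Makarov. On the distortion of boundary sets under conformal mappings. \emph{Proc. London Math. Soc.}, 51, 1985.

\bibitem[McM98]{mcmullen} C.~T.~McMullen. Complex earthquakes and Teichm\"uller theory. \emph{J. Amer. Math. Soc.}, 11, 1998.

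\bibitem[Mou24]{mou} M.~Mourichoux. The bigeodesic Brownian plane. arXiv:2410.00426.

\bibitem[MQ20a]{mq-sle} J.~Miller and W.~Qian. The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions. \emph{Probab. Theory Related Fields}, 177, 2020.

\bibitem[MQ20b]{mq-conf} J.~Miller and W.~Qian. Geodesics in the Brownian map: strong confluence and geometric structure. arXiv:2008.02242.

\bibitem[MS]{ms} J.~Miller and S.~Sheffield. Liouville quantum gravity and the Brownian map I, II, III. \emph{Invent. Math.}, 219, 2020; \emph{Ann. Probab.}, 49, 2021; \emph{Probab. Theory Related Fields}, 179, 2021.

\bibitem[Pom75]{pom1} C.~Pommerenke. \emph{Univalent functions}. Vandenhoeck \& Ruprecht, 1975.

\bibitem[Pom92]{pom2} C.~Pommerenke. \emph{Boundary behaviour of conformal maps}. Springer, 1992.

\bibitem[SS91]{ss} W.~Smith and D.~A.~Stegenga. Exponential integrability of the quasi-hyperbolic metric on H\"older domains. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 16, 1991.

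\bibitem[Wat93]{watabiki} Y.~Watabiki. Analytic study of fractal structure of quantized surface in two-dimensional quantum gravity. \emph{Progr. Theoret. Phys. Suppl.}, 114, 1993.

\end{thebibliography}
\end{document}
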